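\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\IC}{IC}

\begin{document}

\title{The Hodge diamond determines O'Grady's $6$--dimensional example}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an irreducible holomorphic symplectic manifold with the Hodge numbers of O'Grady's sixfold is deformation equivalent to it. Nothing is assumed about the integral cohomology or the Fujiki constant.
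\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove a converse to the theorem of Mongardi, Rapagnetta and Sacc\`a \cite{MRS}: the Hodge diamond that they computed belongs to only one deformation class of irreducible holomorphic symplectic manifolds.

A compact K\"ahler manifold $X$ is irreducible holomorphic symplectic (IHS) if it is simply connected and $H^0(\Omega^2_X)$ is spanned by a symplectic form $\sigma$. The central problem of the subject is to classify these manifolds up to deformation. Three classes are known in dimension six: those of K3$^{[3]}$--type, those of generalized Kummer type, and the class OG6 found by O'Grady \cite{OG1}. Their second Betti numbers are $23$, $7$ and $8$.

O'Grady \cite{OG2} proposed to recognize a deformation class from its Beauville--Bogomolov lattice and its Fujiki constant. Debarre, Huybrechts, Macr\`i and Voisin \cite{DHMV} did so for K3$^{[2]}$--type. The SYZ conjecture has since been proved \cite{EM}, \cite{OA1}, and the base of a Lagrangian fibration is now known to be a projective space \cite{OA2}, \cite{Liu}. Using these results, Fu, Wang and Zheng \cite{FWZ1}, \cite{FWZ2}, \cite{FWZ3} showed that $b_2=23$ characterizes K3$^{[n]}$--type for $n=2,3$ and for $n\geq 10$. In dimension six their argument relies on $b_2$ being as large as possible, which leaves little room for the singular fibers and forces a principal polarization. For OG6 the second Betti number is small and the fibers are not principally polarized. Moreover, the Hodge numbers determine the degree of the polarization only up to a cube.

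We sketch how we deal with this. Let $X\to\P^3$ be a Lagrangian fibration on a sixfold with the Hodge numbers of OG6. Every abelian scheme isogenous to it has a possibly singular symplectic compactification in which the zero section is a Lagrangian $\P^3$. The Hodge--Riemann relations for the class of this $\P^3$ give an inequality between the degree of the polarization and a weighted degree of the discriminant. For the \emph{dual} fibration this inequality is an equality, and the equality bounds the number of singular fibers over a line. Next, the sections over lines sweep out uniruled divisors, and this bounds their heights from below. Comparing the two bounds by the geometry of numbers, we find that the polarization has type $(1,2,2)$ and that the sections over a general line form, modulo torsion, the lattice $D_6$.

The spinor weights of $D_6$ then produce a prime exceptional divisor whose class is divisible by two. For OG6 such a divisor was found by Rapagnetta \cite{Rap}, and it is the branch locus of the double cover of \cite{MRS}. We deform $X$ until this divisor is vertical. The base of the fibration then becomes a fiber of a map, given by theta constants, on a moduli space of abelian threefolds. That map does not depend on $X$, and we obtain the main result.

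\begin{thm}\label{main}
For an IHS manifold $X$ of dimension six, the following are equivalent.
\begin{enumerate}
\item $X$ is of type OG6.
\item $X$ has the Hodge numbers of OG6.
\item $b_2(X)=8$, and $c_2(X)$ lies in the image of $\Sym^2H^2(X,\Q)\to H^4(X,\Q)$.
\end{enumerate}
\end{thm}

As a consequence, the class OG6 is determined by its rational cohomology ring and is closed under derived equivalence, see Corollary \ref{last}.

We do not obtain the classification of all IHS sixfolds, nor do we show that $b_2=8$ alone implies type OG6. The condition on $c_2$ is what provides the equality mentioned above.

The paper is organized as follows. In Section \ref{sec:fib} we recall what we need about Lagrangian fibrations. In Section \ref{sec:models} we construct the isogenous models and prove the inequality. Section \ref{sec:lines} studies sections over lines. In Section \ref{sec:lattice} we determine the polarization and the lattice, and we find the exceptional divisor. Section \ref{sec:aut} lifts certain involutions to the associated double cover. In Section \ref{sec:theta} we conclude by means of theta constants.

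\subsection*{Notations}
Cohomology has rational coefficients unless otherwise stated. We write $q$ for the Beauville--Bogomolov form, normalized in Section \ref{sec:models}, and use it to identify $H_2$ with $H^2$. The line bundle with class $\alpha$ is $\mc O(\alpha)$, and $U$ is the hyperbolic plane. The inclusion of the complement of the discriminant is always denoted by $\jmath$.

\section{The fibration}\label{sec:fib}

Throughout the paper, $X$ is an IHS sixfold such that
\begin{equation}\label{hyp}
b_2(X)=8,\qquad \int_X\sqrt{\td_X}=\tfrac23 .
\end{equation}

\begin{lem}\label{numbers}
Condition (2) of Theorem \ref{main} implies \eqref{hyp}, and condition (3) is equivalent to \eqref{hyp}. Moreover, \eqref{hyp} implies $h^{3,1}(X)\geq12$.
\end{lem}

\begin{proof}
Set $\chi^p=\chi(\Omega^p_X)$. By \cite{FWWZ} and \cite{BS} (see \cite[(2.2), (2.3)]{FWZ2}), every IHS sixfold satisfies
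\[
\int\sqrt{\td}=\frac{3948+19\chi^1+\chi^2}{5760}\leq\frac{b_2+4}{2(b_2+1)},
\]
with equality if and only if $c_2\in\Sym^2H^2$. For OG6 we have $\chi^1=-24$ and $\chi^2=348$ by \cite{MRS}. This gives the first two claims.

Under \eqref{hyp}, $c_2$ is a multiple of the tensor dual to $q$. Hence $c_2^3$ is determined by $b_2$ and by the ratio $(c_2\alpha^4)^3/(\alpha^6)^2$, which is a universal multiple of $\int\sqrt{\td}$ \cite{HS}. The three numbers $c_2^3$, $\int\td$ and $\int\sqrt{\td}$ determine all the Chern numbers, so these agree with those of OG6. Thus $-24=\chi^1=-12+2h^{2,1}-h^{3,1}$.
\end{proof}

Let $\ell\in H^2(X,\Z)$ be any primitive isotropic class; such classes exist since $b_2\geq5$. By \cite{EM}, \cite{OA1}, \cite{OA2}, \cite{Liu} and \cite{KOS}, after a deformation and possibly a change of sign there is a Lagrangian fibration
\[
f:X\to B=\P^3,\qquad f^*\mc O(1)=\mc O(\ell),
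\]
with $X$ projective. We take $X$ very general among the deformations preserving $\ell$ and an ample class, so its Picard number is two.

Let $\Delta$ be the discriminant, let $B^\circ=B\setminus\Delta$, and let $F$ be a smooth fiber. The Hamiltonian flows define an action of $T^*B$ on $X$, which makes $f^{-1}(B^\circ)$ a torsor under the abelian scheme $A=T^*B^\circ/\La$. Here $\La$ is the local system $H_1(F,\Z)$. Set $V=\La\otimes\Q$. The restriction $H^2(X)\to H^2(F)$ has kernel $\ell^\perp$, and its image is spanned by a primitive polarization $\theta$, of some type $(1,d_2,d_3)$. We view $\theta$ as an alternating form on $V$.

\begin{prop}\label{known}
Let $L\subset B$ be a general line.
\begin{enumerate}
\item The fibers over $L\cap\Delta$ are reduced, of type I, II, III or IV. In type I the local monodromy $u$ is a transvection. In the other types $\rk(u-1)=2$, and $u$ has order $6$, $4$, $3$ respectively.
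\item The period map of $f$ is generically finite, and the very general fiber is simple.
\item There is an orthogonal decomposition $H:=H^1(L,\jmath_*V)=T\oplus W$, where $T\simeq\ell^\perp/\ell$ is the part that stays constant as $L$ varies. The space $W$ consists of Hodge classes, and its monodromy group $G$ is finite. If $W\neq0$, it is an absolutely irreducible representation of $G$.
\item The number $\kappa=\sum_{L\cap\Delta}\rk(u-1)$ equals $18+r$, where $r=\dim W$.
\end{enumerate}
\end{prop}

\begin{proof}
Item (1) is \cite[Corollary 1.2]{KOS}; see \cite[Lemma 2.2]{FWZ3}. The period map is generically finite by \cite{GV}. The rest is in \cite[Section 2]{FWZ3}, where the dimension is assumed to be larger, but the parts that we need hold verbatim in dimension six. Namely, the proof of Proposition 2.4 there, without its last sentence, shows that the connected monodromy group acts irreducibly on $V_\C$. This gives simplicity. Items (3) and (4) are Lemma 2.5, Proposition 2.6 and Lemma 2.7 there. They follow from $h^1(L,\Omega^1_B|_L)=1$, from Brylinski's theorem on the Radon transform of a simple perverse sheaf, and from $\dim H=\kappa-12$.
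\end{proof}

Since $X$ is very general, the pair $(B,\Delta)$ and its local system are topologically constant under small deformations preserving $\ell$ and the ample class. Hence Proposition \ref{known} also holds for these. We call them \emph{nearby} fibrations.

Let $\La'\subset V$ be a lattice invariant under monodromy, and let $\La'^\vee\subset V$ be its dual with respect to $\theta$. To each point of $L\cap\Delta$ we attach numbers $\mu,a,n$ and a list of positive rational numbers, which we call the \emph{charges} of $\La'$.

In type I, let $\gamma$ generate $\La'\cap(u-1)V$. Define $a,\mu>0$ by $\theta(\gamma,\La')=a\Z$ and $(u-1)\La'=\mu\Z\gamma$, and set $n=1$. Then $u-1=\pm\frac{\mu}{a}\theta(\cdot,\gamma)\gamma$.

In types II, III, IV, set $\mu=2,3,4$ and $E=(u-1)V$. Let $a$ be the degree of $\theta$ on $\La'\cap E$, and let $n$ be the index of $\La'\cap E$ in the orthogonal projection $\La'_E$ of $\La'$ to $E$. Since $(u-1)\La'_E\subset\La'\cap E$ and $\det(u-1)|_E=\mu-1$, we have $n\in\{1,\mu-1\}$.

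If $n=1$, the charges are $\mu$ copies of $a$. If $n>1$, they are $a$ and $a/n$. Summing over $L\cap\Delta$, and letting $e$ run through all the charges, we set
\[
\tau(\La')=\frac1{12}\sum\frac1e=\frac1{12}\sum\frac{\mu}{a},\qquad
\rho(\La')=\frac1{12}\sum e=\frac1{12}\sum\frac{\mu a}{n},\qquad
d(\La')=\frac16\int_{V_\R/\La'}\theta^3 .
\]
The degree formula of Sawon \cite{Saw}, as extended by Ehrhard (see \cite[Section 2.3]{FWZ2}), reads
\begin{equation}\label{sawon}
d(\La)\,\tau(\La)^3=48\int_X\sqrt{\td_X}=32 .
\end{equation}

\begin{lem}\label{charges}
\begin{enumerate}
\item The charges of $\La'^\vee$ are the inverses of those of $\La'$. The charges of $\La'$ lie in the group generated by $\theta(\La',\La')$. In particular, those of $\La$ are integers dividing $d_3$.
\item There are at least $\kappa$ charges, and exactly $\kappa$ if and only if every $(u-1)\La'$ is saturated in $\La'$.
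\item For a prime $p$, let $\La_p=\{x\in\La\mid\theta(x,\La)\subset p\Z\}$. Then $d(\La_p)\geq p^2d(\La)$ and, in terms of the charges of $\La$,
\[
12\,\tau(\La_p)=\sum_{p\mid e}\frac1e+\frac1{p^2}\sum_{p\nmid e}\frac1e .
\]
\end{enumerate}
\end{lem}

\begin{proof}
In type I, the vector $\gamma/a$ is primitive in $\La'^\vee$. Also, for $\La'=\La$, the generator of $\La_p\cap\Q\gamma$ is $\gamma$ if $p\mid a$, and is $p\gamma$ otherwise. This gives all the local assertions in this type.

In the other types, $\La'^\vee\cap E$ is dual to $\La'_E$, and the pairing between $\La'\cap E$ and $\La'_E$ has elementary divisors $a/n$ and $a$. This gives (1). It also shows that $[\La\cap E:\La_p\cap E]=p^i$, where $i$ is the number of these two divisors that are prime to $p$. If $i=1$, then $n=p$ and $\mu/(pa)=1/a+p^{-2}(n/a)$, so the formula in (3) holds for every $i$. The index of $(u-1)\La'$ in $\La'\cap E$ is $(\mu-1)/n$, which gives (2). Finally, $[\La:\La_p]\geq p^2$ because $\theta$ is nonzero modulo $p$.
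\end{proof}

\section{The isogenous models}\label{sec:models}

A \emph{model} of $\La'$ is a projective, $\Q$--factorial, terminal, primitive symplectic variety $Y\to B$ that compactifies $A'=T^*B^\circ/\La'$, and whose zero section extends to a section $P\simeq\P^3$ contained in the smooth locus. The use of the minimal model program to compactify Lagrangian fibrations is due to Sacc\`a \cite{Sac}. Here we must also keep track of the zero section.

\begin{prop}\label{models}
Every invariant lattice $\La'$ has a model, both for $X$ and for the nearby fibrations.
\end{prop}

\begin{proof}
After rescaling we may assume $\La'\subset\La$. Taking graphs of flows gives a holomorphic map from $T^*B$ to the relative Hilbert scheme of $X\times_BX$. This map is an immersion along the zero section. Indeed, contracting Hamiltonian fields with an ample class gives Matsushita's isomorphism $\Omega^1_B\simeq R^1f_*\mc O_X$ \cite{Mat}, which commutes with base change because all the $R^if_*\mc O_X$ are locally free. So no nonzero covector at $b$ induces the zero derivation on the scheme $X_b$.

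A neighborhood $\mc U$ of the zero section therefore embeds as an open subset in the normalization $\bar A$ of the closure of $A$ in the Hilbert scheme. Over $B^\circ$ this embedding lifts to $A'$, so $\mc U$ is also open in the normalization of $\bar A$ in $\C(A')$. Let $Y_1$ be a projective resolution of the latter that is an isomorphism over $\mc U$.

A multisection of $f$ gives a dominant map $\psi:X\dashrightarrow Y_1$ over $B$, which is an isogeny up to translation on the general fiber. Hence a multiple of $\sigma$ is the pullback of $\sigma'+\eta$, where $\sigma'$ is the canonical form of $T^*B^\circ/\La'$ and $\eta$ is a $2$--form on an open subset of $B$. Taking traces shows that $\sigma'+\eta$ is holomorphic on $Y_1$. Its restriction to the zero section is $\eta$, so $\eta=0$.

The canonical divisor $\operatorname{div}(\sigma'^3)$ is effective and disjoint from $\mc U$. By \cite{HX} and \cite{Lai}, a minimal model program over $B$ ends with a good minimal model $Y$, and it does not modify the complement of this divisor. Since $\mc U$ contains a section, the direct image of $\mc O(kK_Y)$ is generated by $\sigma'^{3k}$ for all $k>0$. Relative semiampleness then forces $\sigma'$ to be nondegenerate on the smooth locus of $Y$. Finally, $Y$ is primitive because it is dominated by $X$.
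\end{proof}

Let $Y$ be a model. We keep the notation $\ell$ and $F$, and we write $Z\subset Y$ for the inverse image of the general line $L$. The singular locus of $Y$ is a union of symplectic leaves of dimension at most $2$ \cite{Nam}, \cite{Kal}. Functions from $B$ Poisson commute, so its image in $B$ has dimension at most $1$. Hence $Y$ is smooth along $Z$, and $Z$ is smooth.

\begin{rem}\label{local}
We use the description of general singular fibers due to Hwang and Oguiso \cite{HO} and to Kim (see \cite[Section 2.3]{FWZ2}). Near a fiber of type I, the family $Z\to L$ is Mumford's degeneration of toric rank one. In the other types it is obtained, by resolving and contracting as for elliptic surfaces, from a cyclic quotient of a smooth family with central fiber isogenous to a product of an elliptic curve and an abelian surface. In each case we may deform the holomorphic part of the period matrix to a constant, and in type I to a split one. So, over a small disc, $Z$ is diffeomorphic to
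\[
(\mc E\times\mathbb T)/(\Z/n),
\]
linearly on the smooth fibers. Here $\mc E$ is an elliptic fibration with a section and one Kodaira fiber of Euler number $\mu$, the torus $\mathbb T$ has complex dimension $2$, and $\Z/n$ acts by translations, freely on $\mathbb T$. The form $\theta$ has degree $a$ on the elliptic factor, and $\int_{\mathbb T}\theta^2=2n\,d(\La')/a$.

The singular fiber is irreducible if and only if $(u-1)\La'$ is saturated. The same description applies to $X$, with $\La'=\La$, because reduced fibers have local sections.
\end{rem}

The classes in $\psi_*T$, the class $\ell$ and an ample class are independent on $Z$, so $b_2(Y)\geq8$. If $Z$ has a reducible fiber, the component meeting $P$ sweeps out a further independent divisor, so $b_2(Y)\geq9$. We normalize $q$ on $Y$ by
\[
\alpha|_F=q(\alpha,\ell)\,\theta ,
\]
and we let $R\in H_2(Y)=H^2(Y)$ be the class of a line in $P$. For the Fujiki relation on $Y$ we refer to \cite{BL}. By the same paper, the monodromy group of locally trivial deformations has finite index in the integral orthogonal group of $q$. These deformations are topologically trivial \cite{AV2}.

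\begin{rem}\label{ruled}
If a prime divisor $D\subset Y$ is swept out by rational curves of class $C$, then $[D]$ is a positive multiple of $C$ (compare \cite{CMP}). Indeed, on a $\P^1$--bundle mapping generically finitely onto $D$, the symplectic form is pulled back from the base. Hence, for $\alpha$ of type $(1,1)$, the number $q(D,\alpha)$ is a constant multiple of $\int_D\alpha(\sigma'\bar\sigma')^2$, and so of $\alpha\cdot C$.
\end{rem}

Write $d,\tau,\rho$ for the invariants of $\La'$.

\begin{prop}\label{constants}
On a model of $\La'$ we have
\[
\int\alpha^6=15d\,q(\alpha)^3,\qquad \int c_2\,\alpha^4=36d\tau\,q(\alpha)^2,\qquad q(R)=-\rho .
\]
\end{prop}

\begin{proof}
The first constant is read from $\int\ell^3\alpha^3=6d\,q(\alpha,\ell)^3$. The class $c_2$ of the smooth locus extends uniquely to $H_8(Y)$ and is invariant under monodromy, so $\int c_2\alpha^4$ is a multiple of $q(\alpha)^2$. On $Z$, this class is localized at the singular fibers, each of which contributes $\mu/n$ times the image of $\mathbb T$. Thus $\int c_2\ell^2\alpha^2=24d\tau$ when $q(\alpha,\ell)=1$, which gives the second constant.

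For a section $s$ of $Z\to L$ and a class $\alpha\in H^2(Z)$ restricting to $\theta$ on $F$, set
\[
\Phi_s(\alpha)=\frac1{12d}\int_Z\alpha^4-2\,\alpha\cdot s .
\]
This does not change if we add a multiple of $[F]$ to $\alpha$. If $\alpha$ comes from $Y$ and $R_s$ is the class of $s$ in $Y$, the Fujiki relation gives
\begin{equation}\label{phi}
\Phi_s(\alpha)=q(\alpha-R_s)-q(R_s).
\end{equation}
So, writing $o$ for the zero section, we must show that $\Phi_o(R|_Z)=\rho$.

The class $R$ is invariant under fiberwise inversion. Away from the singular fibers it is therefore represented by the Betti form $\beta$, that is, the form which equals $\theta$ in flat real coordinates on the fibers. We have $\beta^4=0$ and $\beta|_o=0$. Choose a representative of $R|_Z$ equal to $\beta$ outside the neighborhoods of Remark \ref{local}. Then $\Phi_o(R|_Z)$ is a sum of integrals over these neighborhoods. Each term depends only on the cohomology class in the neighborhood, since two extensions of $\beta$ in the same class differ, relative to the boundary, by a multiple of $[F]$.

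By Remark \ref{ruled}, $R$ has degree zero on the rulings of the fiber components that miss $o$. Its pullback to $\mc E\times\mathbb T$ is thus $a\Xi+\theta|_{\mathbb T}$, where $\Xi$ is the average of the $n$ translates of the zero section of $\mc E$. In type I there may also be a decomposable term in $H^1(\mc E)\otimes H^1(\mathbb T)$, which does not contribute. The local term is therefore $a$ times the corresponding local term of $\Xi^2-2\,\Xi\cdot o$ on $\mc E$.

On a compact elliptic surface with a group of $n$ disjoint torsion sections, the latter terms add up to $-o^2/n=\chi_{\rm top}/(12n)$. Apply this to surfaces whose singular fibers all have the same type I$_1$, II, III or IV, and then to one with a fiber I$_\mu$ and all others I$_1$. The local term on $\mc E$ is found to be $\mu/(12n)$, and the total is $\rho$.
\end{proof}

Projecting the class of a Lagrangian projective space to the subring generated by $H^2$ is a technique used in \cite{HHT} for manifolds of K3$^{[3]}$--type. We apply it to the models.

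\begin{prop}\label{index}
Let $b=b_2(Y)$. Then $\rho^3/d\leq24(b+4)/(b+1)$. If equality holds, then $\rho\tau=(b+4)/3$.
\end{prop}

\begin{proof}
Let $q^\vee\in\Sym^2H^2(Y)$ be dual to $q$, and set
\[
P_0=\frac{R^3}{6d}+\frac{\rho\,R\,q^\vee}{2d(b+4)} .
\]
With $x=\alpha\cdot R$, the Fujiki relation gives $\int R^3\alpha^3=d(6x^3-9\rho x\,q(\alpha))$ and $\int Rq^\vee\alpha^3=3d(b+4)x\,q(\alpha)$. Hence $\int P_0\alpha^3=x^3=\int_P\alpha^3$, so $P'=[P]-P_0$ is orthogonal to $\Sym^3H^2$. The normal bundle of $P$ is $\Omega^1_P$, so $[P]^2=-4$ and
\[
P'^2=-4-\int_PP_0=-4+\frac{\rho^3(b+1)}{6d(b+4)} .
\]

We claim that $P'^2\leq0$, with equality only if $P'=0$ in $\IH^6(Y)$. The class $\omega=R+\rho\ell$ lies in the positive cone and vanishes on $P$. Fourth powers of isotropic classes vanish in $\IH^8(Y)$, as is seen on the periods of nearby deformations. The quotient of $\Sym^\bullet H^2$ by these powers satisfies Poincar\'e duality \cite{Bog}. As $P_0\omega$ is orthogonal to $\Sym^2H^2$, it vanishes, and so $P'\omega=0$.

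The determinants of the Lefschetz operators on $\IH^\bullet(Y)$ are polynomials on $H^2(Y)$ that are invariant up to sign under monodromy. They are therefore nonzero multiples of powers of $q$. So hard Lefschetz holds on the segment from an ample class to $\omega$, and the Hodge--Riemann relations \cite{dCM} persist along it. The claim follows, since $P'$ is an $\omega$--primitive real class of type $(3,3)$.

If equality holds, $P'$ also vanishes on a resolution of $Y$, so $\int_Pc_2\alpha=\int P_0c_2\alpha$. The left side is $-4x$. By Proposition \ref{constants}, the right side is
\[
-6\rho\tau x+6\rho\tau x\,\frac{b+2}{b+4}=-\frac{12\rho\tau x}{b+4}.\qedhere
\]
\end{proof}

\begin{cor}\label{extremal}
\begin{enumerate}
\item Every invariant lattice satisfies $d(\La')\tau(\La')^3\leq32$. If $\La'$ has more than $\kappa$ charges, then $d(\La')\tau(\La')^3\leq156/5$.
\item The lattice $\La$ has exactly $\kappa$ charges, and there is an integer $j\geq1$ such that
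\[
d_2d_3=4j^3,\qquad \sum\frac1e=\frac{24}{j},\qquad \sum e=24j .
\]
\item The groups $(u-1)\La$ generate $\La$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Proposition \ref{index} to $\La'^\vee$, for which $\rho(\La'^\vee)=\tau(\La')$ and $d(\La'^\vee)=1/d(\La')$. We have $b\geq8$, and $b\geq9$ in the second case.

By \eqref{sawon}, equality holds for $\La'=\La$. So $b=8$, there are $\kappa$ charges, and $\rho(\La)\tau(\La)=4$. The rational number $j=2/\tau(\La)$ satisfies $4j^3=d_2d_3$, so it is an integer.

The groups $(u-1)\La$ are saturated, so the invariant lattice that they generate has the same $\tau$ as $\La$. By (1), it has index one in $\La$.
\end{proof}

In particular, the singular fibers over $L$ are irreducible for $X$ and for the models of $\La$ and $\La^\vee$.

\section{The sections over a line}\label{sec:lines}

In this section $\La'$ is $\La$ or $\La^\vee$. Cup product and $\theta$ define a symmetric form $(\ ,\ )$ on $H$, whose sign we choose so that it is positive definite on $W$. Let $H(\La')\subset H$ be the image of $H^1(L,\jmath_*\La')$. The groups $\La'/(u-1)\La'$ are torsion free, so by Poincar\'e duality $H(\La^\vee)$ is the dual lattice of $H(\La)$.

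The sheaf of sections of $Z\to L$ is $\Omega^1_B|_L/\jmath_*\La'$, and $H^0(\Omega^1_B|_L)=0$. So sections are rigid, and modulo torsion they are the Hodge classes in $H(\La')$. A section deforms with $L$, in an irreducible family that is generically finite over the Grassmannian of lines. Following \cite[Section 3]{FWZ3}, we evaluate this family at a very general point $b\in B$. Let $\Pi\simeq\P^2$ be the space of lines through $b$. The next two lemmas hold for $X$ and for the nearby fibrations.

\begin{lem}\label{six}
We have $\dim\IH^2(\Pi,W)=h^{3,1}(X)-6\geq6$. In particular $r\geq1$.
\end{lem}

\begin{proof}
Number the perverse summands $\mc P_0,\dots,\mc P_6$ of $Rf_*\Q$ by their degree on the smooth fibers. By relative hard Lefschetz, a summand of $\mc P_1$ with support of codimension $c\geq1$ contributes to $R^{5+c}f_*\Q$. The fibers have dimension $3$ and are irreducible in codimension one, so there is no such summand. Thus $\mc P_1$ is the intersection complex of $V$. The equality of perverse and Hodge numbers \cite{SY} gives $\dim\IH^3(B,V)=h^{3,1}(X)$.

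Let $\pi:Bl_bB\to\Pi$ be the projection, and normalize $\IC(V)$ to start in degree $0$. On every line through $b$, the local system $V$ has no invariants and no coinvariants. Otherwise the theorem of the fixed part and the simplicity of $X_b$ would make the period map constant on that line.

On such a line, the sheaves $\mc H^1$ and $\mc H^2$ of $\IC(V)$ have finite support, and $\mc H^2$ vanishes except on finitely many lines. So the stalks of $R\pi_*\IC(V)$ vanish in degree $\geq3$, and they vanish in degree $2$ outside a finite set. A summand with support of codimension $c\geq1$ would contribute in some degree $\geq1+c$, so there is none. Therefore $R\pi_*\IC(V)=\IC(H)[-1]$, and
\[
\IH^3(B,V)=\IH^3(Bl_bB,V)=T\oplus\IH^2(\Pi,W).
\]
We conclude by Lemma \ref{numbers}.
\end{proof}

\begin{lem}\label{sweep}
Let $s$ be a section of class $t+\lambda$, with $t\in T$ and $0\neq\lambda\in W$. Its deformations sweep out a prime divisor $D\subset Y$, and $(D|_F)^3\geq|G\lambda|$.
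\end{lem}

\begin{proof}
Let $S\to\Pi$ be the normal finite cover whose general fiber is the monodromy orbit of $s$. It is connected (see \cite[Lemma 3.1]{FWZ3}): as $b$ varies, its components define an irreducible cover of $B$ with a section over the general line, and such a cover is trivial by Bertini's theorem. The permutation representation on the orbit contains $W$. By Lemma \ref{six}, $\dim\IH^2(S)\geq6$.

Evaluation at $b$ is a map $ev:S\dashrightarrow F$. Distinct sections differ at a general point. So $S\dashrightarrow F\times\Pi$ is birational onto its image and, as $|G\lambda|>1$, the map $ev$ is not constant. On the family of rational curves, the symplectic form is pulled back from the parameter space. Hence the image of $d(ev)$ in $T^*_bB$ annihilates the direction of the line. This means that $S$ is birational over $\Pi$ to the projectivized conormal variety of $ev(S)\subset F$.

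Suppose that $ev(S)$ is a curve. Since $F$ is simple, the normalized conormal variety is finite over $\Pi$, and so it equals $S$. It is a $\P^1$--bundle over a smooth curve, so $\dim\IH^2(S)=2$, a contradiction.

Thus $ev(S)=D|_F$ is a divisor whose Gauss map has degree at least $|G\lambda|$. This map is given by sections of the normal bundle, so its degree is at most $(D|_F)^3$.
\end{proof}

\begin{prop}\label{height}
Let $\lambda\neq0$ lie in the projection of $H(\La')$ to $W$. On some nearby fibration there is a section $s$ of class $t+\lambda$, with $t\in T$. Its class in $Y$ satisfies
\[
R_s\equiv R+t\pmod\ell,\qquad q(R_s)=(\lambda,\lambda)-\rho(\La').
\]
The divisor of Lemma \ref{sweep} has class $kR_s$, where $k>0$, the form $k\theta$ is integral on $\La'$, and
\[
k\big((\lambda,\lambda)-\rho(\La')\big)\ \text{ is an integer }\geq-2 .
\]
\end{prop}

\begin{proof}
The vectors $t$ with $t+\lambda\in H(\La')$ form a coset of a lattice in $T$. Choose one whose direction is close to that of a real $(1,1)$--class. It becomes a Hodge class on a nearby fibration, which gives $s$.

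Since the fibers of $Z$ are irreducible, $H^2(Z)=\Q R\oplus H\oplus\Q[F]$, where $\theta$ identifies $H$ with the part on which inversion acts by $-1$. For $v\in H$ we have $v^3=0$ and $\int_Zv^2R^2=-2d\,(v,v)$. So $\Phi_o(R+v)=\rho-(v,v)$. Translation by $s$ is locally a Hamiltonian flow, hence an automorphism of $Z$. Modulo $[F]$, it fixes $H$ and adds the class of $s$ to $R$. Therefore
\begin{equation}\label{translate}
\Phi_s(R+v)=\rho-(v-t-\lambda,\,v-t-\lambda).
\end{equation}
Comparing this with \eqref{phi} for $v\in T$ gives $q=-(\ ,\ )$ on $T$, together with the two formulas for $R_s$.

By Remark \ref{ruled}, $[D]=kR_s$, and then $k\theta=[D|_F]$ is integral. The number $kq(R_s)=D\cdot s$ is an integer because $s$ lies in the smooth locus. For a general member $s$ of the family, the differential of an equation of $D$ is a nonzero map $\mc O(-D)|_s\to\Omega^1_Y|_s\simeq T_Y|_s$. Its image is the symplectic orthogonal of $T_D$, so it lies in the subbundle $T_s\simeq\mc O(2)$. Thus $D\cdot s\geq-2$.
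\end{proof}

\section{The lattice}\label{sec:lattice}

Let $N=H(\La)\cap W$. Its dual lattice $N^\vee$ is the projection of $H(\La^\vee)$ to $W$. Write $\min$ for the least value of $(\lambda,\lambda)$ on nonzero vectors. Proposition \ref{height} has $k\in\Z$ for $\La$ and $k\in d_3\Z$ for $\La^\vee$. With Corollary \ref{extremal}, it gives
\begin{equation}\label{minima}
\min N\geq2j-2,\qquad \min N^\vee\geq\frac2j-\frac2{d_3}.
\end{equation}

We recall two facts about positive definite lattices. For ranks $1,\dots,5$, the product $\min N\cdot\min N^\vee$ is at most $1,\frac43,\frac32,2,2$ respectively \cite{BM}, \cite{PY}. In rank $6$, every lattice satisfies $\min^6\leq\frac{64}3\det$ \cite{CS}.

\begin{prop}\label{jone}
We have $j=1$ and $r=6$, and all the charges of $\La$ equal $1$.
\end{prop}

\begin{proof}
By the Cauchy--Schwarz inequality, $\kappa\leq24$, with equality only if all the charges equal $j$.

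Suppose $j\geq2$, and let $p$ be a prime dividing $j$. If $\kappa=24$, then $\tau(\La_p)=\tau(\La)$ by Lemma \ref{charges}(3), which contradicts Corollary \ref{extremal}(1). So $1\leq r\leq5$, and \eqref{minima} gives
\[
4\Big(1-\frac1j\Big)\Big(1-\frac j{d_3}\Big)\leq\min N\cdot\min N^\vee\leq2 .
\]
If $j\geq4$, then $d_3\geq2j^{3/2}\geq4j$, and the left side is at least $9/4$. If $j=3$, then $d_3\geq18$, and it is at least $20/9$. Thus $j=2$, and $d_3\in\{8,16,32\}$.

The charges are now powers of $2$. Let $\nu$ of them equal $1$. Then $d(\La_2)\geq128$ and $\tau(\La_2)=1-\nu/16$, so Corollary \ref{extremal}(1) gives $\nu\geq6$. The quantity $e-6+8/e$ equals $3$ for $e=1$ and is nonnegative for the other powers of $2$. Summing it over the charges gives $144-6\kappa\geq3\nu$. Hence $\kappa\leq21$ and $r\leq3$.

On the other hand, $\min N\cdot\min N^\vee\geq2-4/d_3\geq3/2$. This forces $r=3$, $d_3=8$ and $\nu=6$. The polarization has type $(1,4,8)$, so its restriction to $\La_2$ has type $(4,4,8)$, and all the charges of $\La_2$ are at least $4$. Their inverses add up to $12\tau(\La_2)=15/2$, so there are at least $30>\kappa$ of them. But
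\[
d(\La_2)\tau(\La_2)^3=128\Big(\frac58\Big)^3=\frac{125}4>\frac{156}5,
\]
which contradicts Corollary \ref{extremal}(1).

So $j=1$. The charges are positive integers with $\sum e=\sum1/e=24$. They are therefore all equal to $1$, and $\kappa=24$.
\end{proof}

It follows that $(u-1)\La^\vee=(u-1)\La$ for every $u$. Hence $K=\La^\vee/\La$ is a constant group of order $16$. By Corollary \ref{extremal}(3), it is the full group of torsion sections of $A$. The cocycles computing $H(\La)$ and $H(\La^\vee)$ are the same, so these two lattices coincide. We denote this unimodular lattice by $H_\Z$, and we set $T_\Z=H_\Z\cap T$.

\begin{prop}\label{dsix}
The polarization has type $(1,2,2)$, the lattice $H_\Z$ is even, and $N\simeq D_6$. The vectors $gx-x$, for $g\in G$ and $x\in H_\Z$, generate $N$.
\end{prop}

\begin{proof}
The lattice $N$ is integral of rank $6$. If it is unimodular, it is $\Z^6$. Otherwise $(\min N^\vee)^6\leq32/3<(3/2)^6$. In both cases there is $\lambda\in N^\vee$ with $0<(\lambda,\lambda)<3/2$. Apply Proposition \ref{height} to $\lambda$ and $\La^\vee$, where $\rho=2$ and $d_3\in\{2,4\}$. We get $k=d_3=2$ and $(\lambda,\lambda)=1$.

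Symmetric line bundles of class $\theta$ on a fiber of $A$ correspond to quadratic refinements of $\theta$ on $\La/2\La$. Four of these vanish on the radical $2\La^\vee/2\La$, and exactly one of the four has Arf invariant $1$. Let $\mc L$ be the corresponding line bundle. Being canonical, it is defined over all of $A$, and it extends to $Z$ with class $R$ modulo $[F]$. By \eqref{translate}, a section $s$ of class $x$ satisfies $(x,x)=2(\mc L\cdot s-\mc L\cdot o)$. The vectors of $H_\Z$ that become Hodge classes on nearby fibrations include all those in an open cone, so they generate $H_\Z$. Thus $H_\Z$ is even.

For $g\in G$ and $x\in H_\Z$ we have $gx-x\in N$. So the differences of vectors in $G\lambda$ lie in the even lattice $N$, and two such unit vectors are proportional or orthogonal. The orbit spans $W$ and has sum zero, so it is $\{\pm e_1,\dots,\pm e_6\}$ for an orthonormal basis. Its differences generate $D_6$, which has no proper even overlattice.
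\end{proof}

\begin{prop}\label{section}
A model $Y$ of $\La$ is smooth and deformation equivalent to $X$. The class $m=R+\ell$ is integral and isotropic, $\mc O(m)|_F=\mc L$, and
\[
H^2(Y,\Z)=\langle\ell,m\rangle\oplus T_\Z\simeq U^{3}\oplus\langle-2\rangle^{2}.
\]
For every $t\in T_\Z$, the Eichler transvection $E_{\ell,t}$ is a monodromy operator.
\end{prop}

\begin{proof}
Over the complement $B'$ of a subset of codimension two, the smooth locus of $f$ is a torsor under $\Omega^1_{B'}/\jmath_*\La$. A multisection shows that its class is torsion, so it comes from some $c\in H^1(B',\jmath_*(V/\La))$. Restriction to $L$ is injective on this group, because $\pi_1(L\setminus\Delta)\to\pi_1(B^\circ)$ is surjective. By Corollary \ref{extremal}(3) we have $H^2(L,\jmath_*\La)=0$, so $H^1(L,\jmath_*(V/\La))=H/H_\Z$.

Represent $c|_L$ by $v\in H$. Since $c|_L$ is invariant under $G$, we have $(v,gx-x)\in\Z$ for all $g\in G$ and $x\in H_\Z$. By Proposition \ref{dsix}, $(v,N)\subset\Z$, so $v\in H_\Z+T$. Hence $c$ comes from a class in $\ell^\perp\subset H^2(X)$. The torsor is then the image of the $(0,2)$--part of this class, which lies in $H^2(\mc O_X)=H^1(B,\Omega^1_B)$.

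Reglue $X$ by the Hamiltonian flows of the opposite cocycle. This gives a deformation of $X$ \cite{AR}, which is K\"ahler \cite{SV}. It has a meromorphic section, so it is projective and birational to $Y$. Then $Y$ is smooth by \cite[Proposition 6.4]{GLR}, and it is deformation equivalent to $X$ by \cite{Huy}.

An extension of $\mc L$ to $Y$ has class $R+c'\ell$, and its degree on a line of $P$ shows that $c'\in\Z$. So $R$ is integral, with $q(R)=-2$ and $q(R,\ell)=1$. Both $R$ and $\ell$ pair integrally with $H^2(Y,\Z)$, so they span a direct summand $U$. Restriction to $Z$ embeds its orthogonal complement in $T_\Z$.

Conversely, let $t\in T_\Z$ become a Hodge class on a small deformation of $(Y,P)$ preserving $\ell$. It defines a section of $A/K$ over each general line. The evaluation map $\Pi\dashrightarrow F/K$ is constant, so these sections form a rational section over $B$. This lifts to $A$ because it does so over $L$. Translation by the lift is a birational automorphism. It fixes $\ell$, acts trivially on $\ell^\perp/\ell$, and sends $R$ to $R+t$ modulo $\ell$. So $t$ is integral and $E_{\ell,t}$ is a monodromy operator. Such vectors $t$ generate $T_\Z$.

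Finally, $(T_\Z,q)$ is even of signature $(2,4)$, and its discriminant form is determined by $N\simeq D_6$. It is therefore $U^2\oplus\langle-2\rangle^2$.
\end{proof}

From now on $q$ is this integral form. The class $\ell$ was arbitrary, so all the above applies to every primitive isotropic class. In particular, all Eichler transvections are monodromy operators, and any isotropic class $m$ with $q(\ell,m)=1$ may be taken in Proposition \ref{section}.

\begin{prop}\label{sigma}
Some deformation of $X$ contains a prime divisor $\Sigma$ of class $2\delta$, where $\delta\in H^2(X,\Z)$ has square $-2$ and divisibility $2$.
\end{prop}

\begin{proof}
Apply Proposition \ref{height} to $\La^\vee$ and $\lambda=\frac12(e_1+\dots+e_6)$, deforming the smooth model $Y$. Then $q(R_s)=-\frac12$ and $k\in\{2,4\}$.

The orbit $G\lambda$ lies in $\lambda+N$, so $(\lambda,\lambda')^2\geq\frac14$ for all $\lambda'\in G\lambda$. By irreducibility and Schur's lemma, these squares add up to $|G\lambda|(\lambda,\lambda)^2/6$. Therefore
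\[
\tfrac38|G\lambda|\geq\tfrac94+\tfrac14(|G\lambda|-1),
\]
that is, $|G\lambda|\geq16$. As $d(\La^\vee)=\frac14$, Lemma \ref{sweep} gives $\frac32k^3\geq16$, so $k=4$.

Let $\Sigma\subset Y$ be the closure of the inverse image of this divisor under $A\to A/K$. By Remark \ref{ruled}, each of its components has class a positive multiple of $R_s$. Distinct prime divisors have nonnegative pairing under $q$, so $\Sigma$ is prime, of class $4R_s$.

Write $R_s=R+t+c'\ell$. Then $2t\in T_\Z$, and $c'\in\Z$ because $q(R,R_s)\in\Z$. So $\delta=2R_s$ is integral. It has square $-2$, and it pairs evenly with $H^2(Y,\Z)$ because $R_s$ is a curve class.
\end{proof}

We have $\delta^\perp\simeq U^3\oplus\langle-2\rangle$. We now choose $\ell$ and $m$ orthogonal to $\delta$, and write
\[
H^2(X,\Z)=\langle\ell,m\rangle\oplus\Z\delta\oplus T_1,\qquad T_1\simeq U^2\oplus\langle-2\rangle .
\]

\section{The automorphisms}\label{sec:aut}

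The finite group $\Aut_0(X)$ of automorphisms acting trivially on $H^2$ is invariant under deformation \cite{HT}. For commuting $g,h\in\Aut_0(X)$ and $\alpha\in H^2(X,\Z)$, let $e_\alpha(g,h)\in\C^*$ be the commutator of their lifts to $\mc O(\alpha)$; these theta groups were studied in \cite{OG3}. When $\alpha$ is not of type $(1,1)$, we use the lifts that preserve a unitary connection with invariant curvature. Thus $e_\alpha$ is invariant under deformation, and $e_{\alpha+\alpha'}=e_\alpha e_{\alpha'}$.

Translations by $K$ act trivially on $H^2$, so they are regular and form a subgroup $K_\ell\simeq(\Z/2)^4$ of $\Aut_0(X)$. A symplectic automorphism of finite order over $B$ is the translation by a torsion section, so $K_\ell$ is the kernel of the action of $\Aut_0(X)$ on $B$. Equivalently, it consists of the elements whose lifts have trace of modulus $4$ on the index of $\mc O(\ell)$. This description holds on every deformation, and it shows that $K_\ell$ is normal.

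On $K_\ell$, the pairing $e_\alpha$ is the Weil pairing of $\theta$ raised to the power $q(\alpha,\ell)$. So it is nondegenerate when $q(\alpha,\ell)$ is odd, and trivial otherwise. Also $e_\ell(g,\cdot)=1$ for $g\in K_\ell$. The same facts hold for $K_m$. Hence $K_\ell\cap K_m=1$, and the two groups commute.

\begin{lem}\label{pairing}
Let $x\in\langle\ell,m\rangle^\perp$ satisfy $q(x)\equiv2\pmod4$, and let $1\neq g\in K_\ell$. Then $e_x(g,\cdot)$ is nontrivial on $K_m$.
\end{lem}

\begin{proof}
The class $w=m+x-\frac12q(x)\ell$ is primitive and isotropic, and it has odd pairing with both $\ell$ and $m$. Take a deformation on which $\pm w$ defines a Lagrangian fibration. The lifts of $K_\ell$, and also those of $K_m$, act on the four dimensional space of sections by the irreducible Heisenberg representation. So a lift of $g$ is not a scalar. By Schur's lemma it fails to commute with a lift of some $h\in K_m$. Finally, $e_w(g,h)=e_x(g,h)$.
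\end{proof}

On a manifold as in Proposition \ref{sigma}, every $g\in\Aut_0(X)$ preserves $\Sigma$. So it has two lifts $\pm\tilde g$ to $\mc O(\delta)$ that fix the equation of $\Sigma$ in $\mc O(2\delta)$. These are its lifts to the double cover branched along $\Sigma$.

\begin{prop}\label{lift}
For $g\in K_\ell$ we have $\tilde g^2=1$.
\end{prop}

\begin{proof}
Since $e_\delta$ is trivial on $K_\ell$, the map $g\mapsto\tilde g^2\in\{\pm1\}$ is a character. It equals $e_m(g_0,\cdot)$ for a unique $g_0\in K_\ell$. Consider the homomorphism
\[
T_1/2T_1\longrightarrow\operatorname{Hom}(K_m,\pm1),\qquad x\longmapsto e_x(g_0,\cdot).
\]
Its kernel $I$ is nonzero, since the two spaces have dimensions $5$ and $4$.

The divisor $\Sigma$ deforms with its class. By the Torelli theorem, every monodromy operator fixing $\delta$ is induced by a deformation of the pair $(X,\Sigma)$ \cite[Section 5]{Mar2}. If the operator also fixes $\ell$ and $m$, the induced automorphism of $\Aut_0(X)$ preserves $K_\ell$, $K_m$ and the character above, so it fixes $g_0$. Hence $I$ is stable under the Eichler transvections of $T_1$.

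Let $y$ generate the summand $\langle-2\rangle$ of $T_1$, and let $0\neq x\in I$. Either $x\equiv y$, or $q(x,z)$ is odd for some isotropic basis vector $z$ of $U^2$. In the second case, $I$ contains $E_{z,y}(x)-x\equiv y+z$. In both cases $I$ contains the class of a vector of square $-2$. By Lemma \ref{pairing}, $g_0=1$.
\end{proof}

\section{The theta constants}\label{sec:theta}

Let $(F,\theta)$ be an abelian threefold of type $(1,2,2)$ with lattice $\La$, and let $\chi:\La\to\{\pm1\}$ be one of the three nontrivial characters that are trivial on $2\La^\vee$. These triples form an irreducible moduli space $\mc M_0$ of dimension $6$.

Let $\mc L$ be the symmetric line bundle defined in the proof of Proposition \ref{dsix}, and let $\mc L'=\mc L\otimes\chi$, whose Arf invariant is $0$. By the Lefschetz formula for inversion, the four sections of $\mc L$ are odd and the four sections of $\mc L'$ are even.

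The form $\theta/2$ is a principal polarization $\Theta$ on the double cover $J$ of $F$ defined by $\chi$. Both $\mc L$ and $\mc L'$ pull back to $\mc O(2\Theta)\otimes\eta$, where $\eta$ is a $2$--torsion line bundle. It is nontrivial because there are odd sections. The odd and even sections of this bundle are $H^0(\mc L)$ and $H^0(\mc L')$ respectively.

\begin{lem}\label{steiner}
Assume that $J$ is the Jacobian of a smooth curve, or a product of three elliptic curves on each of which $\eta$ is nontrivial.
\begin{enumerate}
\item Some section of $\mc L$ has nonzero differential at the origin, and some section of $\mc L'$ is nonzero at the origin.
\item No nonzero section of $\mc L'$ vanishes to order $4$ at the origin.
\end{enumerate}
\end{lem}

\begin{proof}
We use the sections $\vartheta[\epsilon]\vartheta[\epsilon+\eta]$, where $\epsilon$ is a theta characteristic. The pairs $\{\epsilon,\epsilon+\eta\}$ consist of $10$ even pairs, $16$ mixed pairs and $6$ odd pairs. Given (1), to prove (2) it suffices to show that the tangent cones of the odd pairs span a space of quadrics of dimension at least three.

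On the Jacobian of a curve $C$, at most one even theta constant vanishes, and every odd theta function has nonzero differential at the origin. This gives (1). If $C$ is a plane quartic, the six tangent cones are distinct pairs of bitangents. In $H^0(2K_C)$ they are the squares of six pairwise nonproportional elements of the two dimensional space $H^0(K_C+\eta)$, so they span a space of dimension three.

If $C$ is hyperelliptic, its bitangents are replaced by the chords through the eight branch points $a_i$ of the canonical conic. When $\eta$ corresponds to $\{a_1,a_2\}$, the tangent cones restrict to $(x-a_1)(x-a_2)(x-a_i)^2$ on the conic, and these span a space of dimension three. When $\eta$ splits the branch points into two sets of four, the tangent cones span the two distinct pencils of conics through these sets.

In the product case, let $\epsilon_i$ be the odd characteristic on the $i$--th factor. Choose $\epsilon'_i$ so that $\epsilon'_i$ and $\epsilon'_i+\eta_i$ are both even. The characteristics $(\epsilon_1,\epsilon'_2,\epsilon'_3)$ and $(\epsilon'_1,\epsilon'_2,\epsilon'_3)$ give (1). The characteristic $(\epsilon_1,\epsilon_2+\eta_2,\epsilon'_3)$ and its permutations give the tangent cones $z_1z_2$, $z_1z_3$ and $z_2z_3$.
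\end{proof}

Let $\mc M\to\mc M_0$ be the finite cover given by choosing identifications of $\P H^0(\mc L)$ and $\P H^0(\mc L')$ with $\P^3$ that carry the action of $\La^\vee/\La$ to the standard subgroup $(\Z/2)^4\subset PGL_4$. Changes of identification permute its components transitively. There are two rational maps
\[
\gamma:\mc M\dashrightarrow\P^3,\qquad \vartheta:\mc M\dashrightarrow(\P^3)^\vee .
\]
The first is the kernel of the differential at the origin on $H^0(\mc L)$. The second is evaluation at the origin on $H^0(\mc L')$. By the heat equation, the cokernel of $d\vartheta$ is dual to the space of sections of $\mc L'$ vanishing to order $4$. So $\vartheta$ is a submersion, in the Siegel coordinates, at the points considered in Lemma \ref{steiner}.

We now specialize $X$. Take a very general period in the three dimensional period domain of $T_1$. Wall classes have bounded square \cite{AV1}, so the ray of classes $m+c\ell$, with $c\gg0$, crosses no wall. By the Torelli theorem \cite{Mar1}, there is a projective deformation $X_0$ of $X$ with this period such that $\ell$ and $m+c\ell$ are nef and $\delta$ is positive on the K\"ahler cone. Let $f_0:X_0\to B=\P^3$ be the Lagrangian fibration defined by $\ell$.

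\begin{prop}\label{fiber}
The fibration $f_0$ has a rational section, and its smooth fibers define a map $\varphi:B\dashrightarrow\mc M$ such that $\gamma\circ\varphi$ is a linear isomorphism and $\vartheta\circ\varphi$ is constant. Moreover, $\vartheta$ is a submersion at the general point of $\varphi(B)$.
\end{prop}

\begin{proof}
Deform $f_0$, keeping $\ell$ and $m$ algebraic. The general member belongs to the irreducible family containing the manifolds of Proposition \ref{section}, so it has a rational section whose lines have class $m-\ell$. In the limit we obtain a rational section $P_0$ of $f_0$. With $P_0$ as origin, $\mc O(m)$ restricts to $\mc L$ on the smooth fibers.

Let $R_0$ be the class of $P_0$ over a general line. Then $m-\ell-R_0$ is the class of an effective vertical curve, and $m$ is relatively nef. Hence
\begin{equation}\label{degree}
m\cdot R_0\leq-1 .
\end{equation}
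On the very general member, $K_\ell$ acts transitively on the rational sections. So every element of $K_m$, after composition with a suitable element of $K_\ell$, preserves $P_0$.

The limit of $\Sigma$ is an effective divisor of class $2\delta$. It is vertical, because $q(\delta,\ell)=0$. So $\mc O(\delta)|_F$ is the flat bundle of a character $\chi:\La\to\{\pm1\}$. If $g$ is the translation by $x\in\La^\vee$, parallel transport along $x$ is one of the lifts $\pm\tilde g$, and its square is $\chi(2x)$. By Proposition \ref{lift}, $\chi$ is trivial on $2\La^\vee$.

If $\chi$ were trivial, $f_{0*}\mc O(\delta)$ would have rank one. The lifts of $K_\ell$ would act on it by constants, so they would commute with the lifts of $K_m$. This contradicts Lemma \ref{pairing} for $x=\delta$. Thus the smooth fibers define a map to $\mc M_0$.

The local system $V$ of $f_0$ is irreducible over $\Q$, since $H^2(X_0)\to H^2(F)$ has rank one. Monodromy therefore permutes the indecomposable factors of the general $J$ transitively, and it preserves $\eta$. So Lemma \ref{steiner} applies to the general fiber.

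The classes $m$ and $w_\pm=m\pm\delta+\ell$ are primitive and isotropic, and they lie in the closure of the positive cone. By SYZ on very general deformations and semicontinuity, their line bundles have nonzero sections on $X_0$. Choose a subspace $S_\pm\subset H^0(\mc O(w_\pm))$ that is irreducible under the lifts of $K_\ell$. Choose also $S\subset H^0(\mc O(m))$ irreducible under the lifts of $K_\ell\times K_m$. Since $K_m$ is the radical of $e_m$, all three spaces have dimension $4$ and are irreducible under the lifts of $K_\ell$. So, for general $F$, restriction gives isomorphisms $S\simeq H^0(F,\mc L)$ and $S_\pm\simeq H^0(F,\mc L')$. The isomorphisms for $S$ and $S_+$ define $\varphi$.

By Lemma \ref{steiner}(1), neither $S_+$ nor $S_-$ vanishes identically on $P_0$. Hence $m\cdot R_0+1\pm\delta\cdot R_0\geq0$. With \eqref{degree}, this gives $m\cdot R_0=-1$ and $w_+\cdot R_0=0$. The bundle $\mc O(w_+)$ is therefore trivial on $P_0$ outside codimension two. Evaluation along $P_0$ is then a fixed functional on $S_+$, so $\vartheta\circ\varphi$ is constant.

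The sections in $S$ vanish on $P_0$, whose conormal bundle is $T_B$ outside codimension two. Their differentials define a map
\[
S\longrightarrow H^0(B,T_B(-1))\simeq\C^4,
\]
which is nonzero by Lemma \ref{steiner}(1). Its image is invariant under the projective action of $K_m$, which is irreducible. So the map is an isomorphism, and the Euler sequence shows that $\gamma\circ\varphi$ is a linear isomorphism.
\end{proof}

We can now prove the main result.

\begin{thm}\label{unique}
Any two IHS sixfolds satisfying \eqref{hyp} are deformation equivalent.
\end{thm}

\begin{proof}
By Proposition \ref{fiber}, $\varphi$ maps $B$ birationally onto a component of a fiber of $\vartheta$, with inverse $\gamma$. We use $\gamma$ to identify $B$ with a fixed $\P^3$.

Let $X_0$ vary in its three dimensional algebraic family. Suppose that the point $\vartheta\varphi(B)$ were constant along a curve through a general member. Since $\vartheta$ is a submersion, $\varphi(B)$ would be constant along this curve, and hence so would the variation of Hodge structure $V$ on $B$. But $\IH^1(B,V)$ contains the transcendental part of $H^2(X_0)$, whose period varies. This contradiction shows that the point $\vartheta\varphi(B)$ moves in dimension three. The varieties $\varphi(B)$ therefore sweep out a dense subset of a component of $\mc M$.

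Let $X'$ be a second sixfold satisfying \eqref{hyp}, with corresponding manifolds $X'_0$ and maps $\varphi'$. After changing the identifications, the two families sweep out the same component of $\mc M$. A very general point of this component lies on some $\varphi(B)$ and on some $\varphi'(B)$. Both are the component of the fiber of $\vartheta$ through that point, so $\varphi=\varphi'$.

A very general polarized abelian threefold has automorphism group $\{\pm1\}$. So the generic fibers of $f_0$ and $f'_0$ are abelian varieties that differ by a quadratic twist. If the twist were ramified along a divisor, the two local monodromies there would be $u$ and $-u$. For a Lagrangian fibration with a rational section, a local monodromy in codimension one fixes a subspace of codimension at most $2$ \cite{HO}. In rank $6$, this cannot hold for both $u$ and $-u$. The twist is therefore unramified on $\P^3$, hence trivial.

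So $X_0$ and $X'_0$ are birational, and they are deformation equivalent by \cite{Huy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (1) implies (2), and (2) implies (3) by Lemma \ref{numbers}. If (3) holds, both $X$ and O'Grady's sixfold satisfy \eqref{hyp}, so Theorem \ref{unique} gives (1).
\end{proof}

\begin{cor}\label{last}
\begin{enumerate}
\item An IHS manifold whose rational cohomology ring is isomorphic to that of OG6, as a graded ring, is of type OG6.
\item A smooth projective variety that is derived equivalent to one of type OG6 is of type OG6.
\end{enumerate}
\end{cor}

\begin{proof}
The cohomology ring of an IHS manifold determines its Looijenga--Lunts--Verbitsky decomposition, and hence its Hodge numbers \cite{GKLR}. A Fourier--Mukai partner of an IHS variety is IHS \cite{HN} and has the same Hodge numbers \cite{Tae}. In both cases Theorem \ref{main} applies.
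\end{proof}

\begin{thebibliography}{FWWZ}

\bibitem[AR]{AR} A. Abasheva, V. Rogov, \emph{Shafarevich--Tate groups of holomorphic Lagrangian fibrations}, arXiv:2112.10921.
\bibitem[AV1]{AV1} E. Amerik, M. Verbitsky, \emph{Collections of orbits of hyperplane type in homogeneous spaces, homogeneous dynamics, and hyperk\"ahler geometry}, IMRN (2020).
\bibitem[AV2]{AV2} E. Amerik, M. Verbitsky, \emph{Contraction centers in families of hyperk\"ahler manifolds}, Selecta Math. 27 (2021).
\bibitem[BL]{BL} B. Bakker, C. Lehn, \emph{The global moduli theory of symplectic varieties}, J. Reine Angew. Math. 790 (2022).
\bibitem[BS]{BS} T. Beckmann, J. Song, \emph{Second Chern class and Fujiki constants of hyperk\"ahler manifolds}, arXiv:2201.07767.
\bibitem[BM]{BM} A.-M. Berg\'e, J. Martinet, \emph{Sur un probl\`eme de dualit\'e li\'e aux sph\`eres en g\'eom\'etrie des nombres}, J. Number Theory 32 (1989).
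\bibitem[Bo]{Bog} F. Bogomolov, \emph{On the cohomology ring of a simple hyperk\"ahler manifold (on the results of Verbitsky)}, Geom. Funct. Anal. 6 (1996).
\bibitem[CMP]{CMP} F. Charles, G. Mongardi, G. Pacienza, \emph{Families of rational curves on holomorphic symplectic varieties and applications to $0$--cycles}, Compos. Math. 160 (2024).
\bibitem[CS]{CS} J. Conway, N. Sloane, \emph{Sphere packings, lattices and groups}, Springer.
\bibitem[dCM]{dCM} M. de Cataldo, L. Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'ENS 38 (2005).
\bibitem[DHMV]{DHMV} O. Debarre, D. Huybrechts, E. Macr\`i, C. Voisin, \emph{Computing Riemann--Roch polynomials and classifying hyper-K\"ahler fourfolds}, arXiv:2201.08152.
\bibitem[EM]{EM} P. Engel, M. Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.
\bibitem[FWWZ]{FWWZ} J. Fu, B. Wang, S. Wang, Z. Zheng, \emph{A sharp bound for the second Betti number of hyperk\"ahler sixfolds}, arXiv:2610.15803.
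\bibitem[FWZ1]{FWZ1} J. Fu, S. Wang, Z. Zheng, \emph{Hyperk\"ahler fourfolds with $b_2=23$ are of $K3^{[2]}$ type}, arXiv:2612.04197.
\bibitem[FWZ2]{FWZ2} J. Fu, S. Wang, Z. Zheng, \emph{Hyperk\"ahler sixfolds with $b_2=23$ are of $K3^{[3]}$ type}, arXiv:2612.20921.
\bibitem[FWZ3]{FWZ3} J. Fu, S. Wang, Z. Zheng, \emph{The second Betti number of hyperk\"ahler manifolds in high dimensions}, arXiv:2612.20935.
\bibitem[GV]{GV} B. van Geemen, C. Voisin, \emph{On a conjecture of Matsushita}, IMRN (2016).
\bibitem[GLR]{GLR} D. Greb, C. Lehn, S. Rollenske, \emph{Lagrangian fibrations on hyperk\"ahler manifolds: on a question of Beauville}, Ann. Sci. \'ENS 46 (2013).
\bibitem[GKLR]{GKLR} M. Green, Y.-J. Kim, R. Laza, C. Robles, \emph{The LLV decomposition of hyper-K\"ahler cohomology}, Math. Ann. 382 (2022).
\bibitem[HX]{HX} C. Hacon, C. Xu, \emph{Existence of log canonical closures}, Invent. Math. 192 (2013).
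\bibitem[HHT]{HHT} D. Harvey, B. Hassett, Y. Tschinkel, \emph{Characterizing projective spaces on deformations of Hilbert schemes of K3 surfaces}, Comm. Pure Appl. Math. 65 (2012).
\bibitem[HT]{HT} B. Hassett, Y. Tschinkel, \emph{Hodge theory and Lagrangian planes on generalized Kummer fourfolds}, Mosc. Math. J. 13 (2013).
\bibitem[HS]{HS} N. Hitchin, J. Sawon, \emph{Curvature and characteristic numbers of hyper-K\"ahler manifolds}, Duke Math. J. 106 (2001).
\bibitem[Hu]{Huy} D. Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999).
\bibitem[HN]{HN} D. Huybrechts, M. Nieper-Wisskirchen, \emph{Remarks on derived equivalences of Ricci-flat manifolds}, Math. Z. 267 (2011).
\bibitem[HO]{HO} J.-M. Hwang, K. Oguiso, \emph{Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration}, Amer. J. Math. 131 (2009).
\bibitem[Ka]{Kal} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).
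\bibitem[KOS]{KOS} Y.-J. Kim, K. Oguiso, E. Shinder, \emph{Obstructions for codimension one multiple fibers of Lagrangian and Calabi--Yau fibrations}, arXiv:2608.10102.
\bibitem[La]{Lai} C.-J. Lai, \emph{Varieties fibered by good minimal models}, Math. Ann. 350 (2011).
\bibitem[Li]{Liu} Z. Liu, \emph{Smoothness criterion for Fano orbifolds and bases of Lagrangian fibrations}, arXiv:2610.20496.
\bibitem[Mar1]{Mar1} E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in Complex and differential geometry, Springer, 2011.
\bibitem[Mar2]{Mar2} E. Markman, \emph{Prime exceptional divisors on holomorphic symplectic varieties and monodromy reflections}, Kyoto J. Math. 53 (2013).
\bibitem[Mat]{Mat} D. Matsushita, \emph{Higher direct images of dualizing sheaves of Lagrangian fibrations}, Amer. J. Math. 127 (2005).
\bibitem[MRS]{MRS} G. Mongardi, A. Rapagnetta, G. Sacc\`a, \emph{The Hodge diamond of O'Grady's six-dimensional example}, Compos. Math. 154 (2018).
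\bibitem[Na]{Nam} Y. Namikawa, \emph{A note on symplectic singularities}, arXiv:math/0101028.
\bibitem[OG1]{OG1} K. O'Grady, \emph{A new six-dimensional irreducible symplectic variety}, J. Algebraic Geom. 12 (2003).
\bibitem[OG2]{OG2} K. O'Grady, \emph{Irreducible symplectic $4$--folds numerically equivalent to $(K3)^{[2]}$}, Commun. Contemp. Math. 10 (2008).
\bibitem[OG3]{OG3} K. O'Grady, \emph{Theta groups and projective models of hyperk\"ahler varieties}, preprint, 2022.
\bibitem[OA1]{OA1} OpenAI, \emph{The strong hyperk\"ahler SYZ conjecture}, preprint, 2026, github.com/openai/math.
\bibitem[OA2]{OA2} OpenAI, \emph{Projective-space bases of Lagrangian fibrations}, preprint, 2026, github.com/openai/math.
\bibitem[PY]{PY} C. Poor, D. Yuen, \emph{The Berg\'e--Martinet constant and slopes of Siegel cusp forms}, Bull. London Math. Soc. 38 (2006).
\bibitem[Ra]{Rap} A. Rapagnetta, \emph{Topological invariants of O'Grady's six dimensional irreducible symplectic variety}, Math. Z. 256 (2007).
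\bibitem[Sac]{Sac} G. Sacc\`a, \emph{Compactifying Lagrangian fibrations}, arXiv:2411.06505.
\bibitem[Saw]{Saw} J. Sawon, \emph{On the discriminant locus of a Lagrangian fibration}, Math. Ann. 341 (2008).
\bibitem[SY]{SY} J. Shen, Q. Yin, \emph{Topology of Lagrangian fibrations and Hodge theory of hyper-K\"ahler manifolds}, Duke Math. J. 171 (2022).
\bibitem[SV]{SV} A. Soldatenkov, M. Verbitsky, \emph{Hermitian-symplectic and K\"ahler structures on degenerate twistor deformations}, preprint, 2024.
\bibitem[Ta]{Tae} L. Taelman, \emph{Derived equivalences of hyperk\"ahler varieties}, Geom. Topol. 27 (2023).

\end{thebibliography}

\end{document}
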